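# Self-adjointness of the stress tensor and a locally covariant S-matrix for the relative Cauchy evolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brunetti, Fredenhagen and Verch proved that the derivative of the relative Cauchy evolution of the Klein–Gordon field is, as a quadratic form, the commutator with the stress tensor. We prove two stronger statements, for every globally hyperbolic spacetime and every quasifree Hadamard state. First, every real Wick square with at most two derivatives is essentially self-adjoint. This includes the stress tensor with arbitrary real smearing, and the bound on the number of derivatives is sharp. Second, in four dimensions the renormalized stress tensor integrates to local unitaries that implement the relative Cauchy evolution. These unitaries are locally covariant, independent of the state, and satisfy causal factorization with no phase factor.

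## 1. Previous results and what is new

Theorem 4.3 of [BFV] identifies the first derivative of the relative Cauchy evolution $\beta_g$ with a commutator with the stress tensor $T$, in the sense of quadratic forms. It does not show that $T(h)$ is essentially self-adjoint, or that $T$ generates $\beta_g$ for finite perturbations. Remark (C) in [BFV, §2.5] suggests that local covariance and a generator property might fix the phase of the S-matrix non-perturbatively.

The best previous results that I know are the following.

**Self-adjointness.** Sanders [Sa] proved essential self-adjointness in quasifree Hadamard representations for the Wick square without derivatives, smeared with a sum of squares of test functions. With derivatives and the same smearings, he reduced the question to an unresolved one-particle problem. For ground states on static spacetimes, commutator estimates with the Hamiltonian are available. Remark 4.3 of [M2], from 2026, describes the general case as a difficult issue.

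**Implementation.**

- Wald [W2] and Dimock [D] implemented compactly supported perturbations of Minkowski space by unitaries.
- Buchholz and Fredenhagen [BF] showed that on Minkowski space the phases can be chosen to satisfy causal factorization. Their cohomological argument does not address continuity or differentiability.
- Strohmaier [St] constructed local implementers, differentiable on a dense domain, for pure quasifree Hadamard states on curved spacetimes. His causal factorization holds up to a phase, and he asks whether a natural choice makes it exact.
- Hollands and Wald [HW] established the compatibility of $T$ with changes of the metric in perturbation theory. Schenkel and Zahn [SZ], working mainly with gauge backgrounds, formulated locally covariant implementers as formal power series. They left their realization as unitaries open.

Theorem A settles the self-adjointness problem for the stress tensor and shows that the analogous statement with four derivatives is false. Theorem B constructs implementers with exact phases. For metric perturbations of the four-dimensional Klein–Gordon field, it carries out the suggestion of [BFV] and answers Strohmaier's question.

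The implementers are attached to homotopy classes of paths of metrics. They are therefore single-valued on the star-shaped sets of metrics used in [BFV, §4.1]. I do not claim that non-contractible loops of metrics have trivial holonomy.

## 2. Setting and statements

### Fields and Wick squares

Let $M$ be globally hyperbolic, of dimension $d\ge2$ and signature $(+,-,\dots,-)$. For real smooth $V$, the operator
$$Ku=(\Box+V)u\,d\mathrm{vol}$$
maps functions to densities. We write $(f,u)$ for the bilinear pairing of densities with functions, identify operators with their kernels, and denote transposes by ${}^{T}$. Let $R$ and $A$ be the Green operators with future and past support respectively, and put $E=A-R$.

A quasifree state, pure or mixed, is given by a linear map $\kappa$ from complex test densities to a Hilbert space $\mathfrak h$. Its range $\mathfrak d$ is dense, and
$$\kappa K=0,\qquad \omega(f,f')=\langle\kappa\bar f,\kappa f'\rangle,\qquad \omega-\omega^T=iE .$$
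The state is Hadamard if the vector-valued distribution $\kappa$ has wavefront set in the set $\mathcal N$ of nonzero null covectors of positive frequency [R, SVW]. In that case $\omega$ maps test densities to smooth functions. Two Hadamard two-point functions differ by a smooth real symmetric kernel.

On the Fock space over $\mathfrak h$, with vacuum $\Omega$, put
$$\Phi(v)=a(v)+a^*(v),\qquad W(v)=e^{i\Phi(v)},\qquad \varphi(f)=\Phi(\kappa f)\quad(f\text{ real}).$$
The Wightman domain $\mathcal D$ is the algebraic symmetric tensor algebra over $\mathfrak d$. The space $\mathcal V=\operatorname{span}W(\mathfrak d)\mathcal D$ contains the form domain used in [BFV].

For open $O\subset M$, let $\mathsf H(O)$ be the closure of $\{\kappa f: f\text{ real},\ \operatorname{supp}f\subset O\}$. The local von Neumann algebra is $\mathfrak M(O)=W(\mathsf H(O))''$.

Let $\mathcal P$ be the space of real, formally symmetric differential operators from functions to densities with compactly supported smooth coefficients. For $P\in\mathcal P$, let $\operatorname{Tr}(Pw)$ be the pairing of the kernel of $P$ with a kernel $w$ that is sufficiently differentiable near the diagonal.

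For $v\in\mathfrak h$, define distributional solutions $v^\sharp$ and $u_v$ by
$$(f,v^\sharp)=\langle\kappa\bar f,v\rangle,\qquad u_v=2\operatorname{Im}v^\sharp .$$
They are smooth for $v\in\mathfrak d$, and $u_{\kappa f}=Ef$ for real $f$.

The Wick square $Q(P)=\frac12{:}(P\varphi,\varphi){:}$ of [BFK] is the operator on $\mathcal D$ given by
$$Q(P)=d\Gamma(q)+\tfrac12\big(a^*(b)+a(b)\big),\qquad qv=\kappa(Pv^\sharp),\qquad b=(\kappa\otimes\kappa)(P).\tag{1}$$
Here $a^*(v\otimes v')=a^*(v)a^*(v')$, and $q$ is symmetric on $\mathfrak d$. The symmetric tensor $b\in\mathfrak h\otimes\mathfrak h$ exists by Hörmander's criterion, since the kernel of $P$ is conormal to the diagonal.

We also regard $b$ as the antilinear Hilbert–Schmidt operator $bv=\kappa(P\overline{v^\sharp})$. The commutation relations give, for $v\in\mathfrak d$,
$$i[Q(P),\Phi(v)]=\Phi(Lv),\qquad Lv=iqv-ibv=-\kappa(Pu_v).\tag{2}$$
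By (2) and the usual number estimates, the exponential series for $W(v)\Psi$ converges in the graph norm of $Q(P)$ when $v\in\mathfrak d$ and $\Psi\in\mathcal D$. So the closure of $Q(P)$, which we denote by the same symbol, is defined on $\mathcal V$.

**Theorem A.**

1. *For every $M$, $V$ and quasifree Hadamard state as above, and every $P\in\mathcal P$ of order at most two, $Q(P)$ is essentially self-adjoint on $\mathcal D$. Moreover, $e^{itQ(P)}\in\mathfrak M(O)$ for every open $O\supset\operatorname{supp}P$.*
2. *In the massless vacuum on four-dimensional Minkowski space, there is a $P\in\mathcal P$ of order four for which $Q(P)$ is not essentially self-adjoint on $\mathcal D$.*

Real symmetric scalar operators have even order, so the threshold is exact.

### The stress tensor

For Theorem B, let $d=4$ and $V=m^2+\xi\,\mathrm{Scal}$, with constants $m,\xi$ as in [BFV]. For a real symmetric test tensor $h$, put $P_h=\partial_sK_{g+sh}|_{s=0}\in\mathcal P$. Let
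$$H=\frac1{8\pi^2}\Big(\frac{\mathsf U}{\sigma_+}+\mathsf V\log\frac{\sigma_+}{\ell^2}\Big)$$
be the Hadamard parametrix with length scale $\ell$, with the series $\mathsf V$ truncated at sufficiently high order. The renormalized stress tensor is
$$T(h)=2Q(P_h)+2\tau(h),\qquad 2\tau(h)=\operatorname{Tr}\big(P_h(\omega-H)\big)+\int C^{ab}h_{ab}\,d\mathrm{vol}.\tag{3}$$
Here $C^{ab}$ is any fixed local curvature polynomial of dimension four, polynomial in $m^2$, that makes $T$ conserved for all $m$ and $\ell$. Such tensors exist [W1, M1].

For compactly supported $X$ we have $P_{\mathcal L_Xg}=\mathcal L_XK-K\mathcal L_X$, for which $q=b=0$. Together with conservation this gives
$$Q(P_{\mathcal L_Xg})=0,\qquad \tau(\mathcal L_Xg)=0.\tag{4}$$

By Theorem A, **every $T(h)$ is essentially self-adjoint on $\mathcal D$**. It also follows that $T(h)$ and $T(k)$ commute strongly when their supports are causally disjoint.

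### Finite perturbations

Fix a background metric $\mathring g$. Objects without a metric subscript refer to it. Let $\mathcal G$ be the set of time-oriented globally hyperbolic metrics that agree with $\mathring g$, including time orientation, outside a compact set. A smooth family in $\mathcal G$ is jointly smooth and agrees with $\mathring g$ outside one compact set.

For $g\in\mathcal G$ put
$$D_g=K_g-K,\qquad \kappa_g=\kappa(1-D_gA_g).$$
As recalled in §4, $\kappa_g$ defines the Hadamard state $\omega_g$ on $(M,g)$ that agrees with $\omega$ in the past. It has the same $\mathfrak h$, $\mathfrak d$ and $\mathcal D$. Write $T_g$ for its stress tensor.

In this notation, the relative Cauchy evolution of [BFV] is determined by
$$\beta_g(W(\kappa f))=W(\kappa_gf)\quad\text{for real }f\text{ supported outside }J^-(\operatorname{supp}(g-\mathring g)).$$

Let $\widetilde{\mathcal G}$ be the set of piecewise smooth paths in $\mathcal G$ starting at $\mathring g$, modulo smooth homotopy with fixed endpoints. We denote a class by its endpoint. When $g$ moves in a family, its path is continued along that family.

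We use local quasi-equivalence in the following form [Ve; BFV, Theorems 3.2 and 3.4]. Let $\psi:M\to M'$ be a morphism in the sense of [BFV], and choose any quasifree Hadamard states on $M$ and $M'$. For relatively compact open $O$, there is a normal isomorphism
$$\iota:\mathfrak M(O)\to\mathfrak M_{M'}(\psi O),\qquad \iota(W(\kappa f))=W(\kappa'\psi_*f).$$
Perturbations in $\mathcal G$ push forward to globally hyperbolic perturbations of $M'$, and $\psi$ remains a morphism for the perturbed metrics [FV, §3].

**Theorem B.** *For each four-dimensional $(M,\mathring g)$ and each quasifree Hadamard state, there is a unique family of unitaries $S(g)$, $g\in\widetilde{\mathcal G}$, with $S(\mathring g)=1$ and the following two properties.*

**(a) Local implementation.** *$S(g)^*W(\kappa f)S(g)=\beta_g(W(\kappa f))$ for all real $f$. Moreover, $S(g)\in\mathfrak M(O)$ for every open $O\supset\operatorname{supp}(g-\mathring g)$.*

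**(b) Generator.** *Along every smooth path $g_s$, and for every $\Psi\in\mathcal V$, the vector $S(g_s)\Psi$ is $C^1$ in norm, and*
$$\frac d{ds}S(g_s)\Psi=-\frac i2\,S(g_s)\,T_{g_s}(\dot g_s)\Psi .$$

*This family also has the following properties.*

**(c) Change of background.** *$S(g')=S(g)S_g(g')$, where $S_g$ is the family for the background $g$ and the state $\omega_g$.*

**(d) Exact causal factorization.** *Let $g+h_s+k_r$, $(s,r)\in[0,1]^2$, be a smooth family with $h_0=k_0=0$. Suppose that $h_s$ and $k_r$ are supported in compact sets $C_+$ and $C_-$ with $C_+\cap J_g^-(C_-)=\emptyset$. Then*
$$S(g+h_1+k_1)=S(g+h_1)\,S(g)^{-1}\,S(g+k_1).$$

**(e) Diffeomorphism invariance.** *$S(\psi_r^*g)=S(g)$ for every compactly supported isotopy $\psi_r$ with $\psi_0=\mathrm{id}$.*

**(f) Local covariance and state independence.** *For every morphism $\psi:M\to M'$ and arbitrary quasifree Hadamard states on $M$ and $M'$,*
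$$\iota(S(g))=S'(\psi_*g),\qquad \iota(e^{itT(h)})=e^{itT'(\psi_*h)}.$$

Differentiating (a) at $\mathring g$ by means of (b) gives $\delta_h\beta(W)=\frac i2[T(h),W]$ as forms on $\mathcal V$. This is Theorem 4.3 of [BFV]. The sign differs because the propagator used in their proof is minus our $E$.

## 3. Proof of Theorem A

The main point is that the classical Hamiltonian flow of a second-order Wick square preserves smoothness for all times.

**Lemma 1.** *Let $P\in\mathcal P$ have order at most two, and let $u$ be a real smooth solution of $Ku=0$. There is a smooth family $f_s$, $s\in\mathbb R$, of real test densities supported in $\operatorname{supp}P$ such that*
$$f_0=0,\qquad \partial_sf_s=P(u-Ef_s).$$

*Proof.* Write $M=\mathbb R\times\Sigma$ with metric $N^2dt^2-\gamma_t$ [BS]. We work on a compact time interval $I$ whose interior contains $0$ and the time support of $P$. Suppose first that $\Sigma$ is compact, and let $\Psi^k$ denote the pseudodifferential operators of order $k$ on $\Sigma$.

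We have $K=\rho(\partial_t^2+r\partial_t+\mathcal A_t)$, where $\rho$ is a positive density and $\mathcal A_t$ has principal symbol $\lambda^2$, with $\lambda=N|\zeta|_{\gamma_t}$. Choose a smooth family of invertible $\Lambda_t\in\Psi^1$ with principal symbol $\lambda$.

In the variables $(\partial_t\pm i\Lambda_t)u$, the equation $Ku=f$ becomes a first-order system with principal part $\operatorname{diag}(i\lambda,-i\lambda)$. The eigenvalues are distinct, so Taylor's decoupling [T, Ch. IX, §1] applies. After an invertible change of variables in $1+\Psi^{-1}$, the system reads
$$\partial_ty=\big(i\operatorname{diag}(a_+,a_-)+r_\infty\big)y+(1+r_{-1})\binom11\rho^{-1}f .$$
Here $a_\pm(t)\in\Psi^1$ have principal symbols $\pm\lambda$, $r_{-1}\in\Psi^{-1}$, and $r_\infty$ is smoothing. Modulo smoothing operators, the propagator $U(t,t')$ equals $\operatorname{diag}(U_+,U_-)$, where $U_\pm$ are the propagators of $ia_\pm$.

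Let $p$ be the principal symbol of $\rho^{-1}P$ in order two, which is real. For a homogeneous solution $u$, eliminate $\partial_t^2u$ by the equation. This gives
$$\rho^{-1}Pu=c_+y_++c_-y_-,$$
where $c_\pm\in\Psi^1$ have principal symbols $\pm p(t,x;\pm\lambda,\zeta)/(2i\lambda)$.

The source term for $f=Pu$ is therefore $\mathcal C(t)y(t)$, where the matrix $\mathcal C(t)\in\Psi^1$ has compact support in $t$. Its diagonal entries have imaginary principal symbols. By Duhamel's formula, the map $u\mapsto-EPu$ acts on data at $t=0$ as
$$X=\int U(0,t)\,\mathcal C(t)\,U(t,0)\,dt .$$

By Egorov's theorem [T, Ch. VIII], the diagonal entries of $X$ belong to $\Psi^1$ and have imaginary principal symbols.

For the entry $X_{+-}$, choose $Y(t)\in\Psi^0$, compactly supported in $t$, with principal symbol $\sigma(\mathcal C_{+-})/(-2i\lambda)$. Then
$$\partial_t\big(U_+(0,t)YU_-(t,0)\big)=U_+(0,t)\big(\dot Y-ia_+Y+iYa_-\big)U_-(t,0).$$
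The middle factor on the right equals $\mathcal C_{+-}$ modulo $\Psi^0$, and the left side integrates to zero. Hence $X_{+-}$ is bounded on every Sobolev space $H^k(\Sigma)$. The same argument applies to $X_{-+}$.

A first-order operator with imaginary principal symbol generates a strongly continuous group on every $H^k(\Sigma)$ [T, Ch. IV]. By bounded perturbation, so does $X$. We can therefore solve
$$\partial_s\tilde u_s=-EP\tilde u_s-E(Pu),\qquad \tilde u_0=0,$$
in the space of smooth solutions, for all $s$. The solution is real by uniqueness. Put $f_s=\int_0^s(P\tilde u_r+Pu)\,dr$. Then $\tilde u_s=-Ef_s$, so $f_s$ has the required properties.

This construction uses $u$ only through the test density $Pu$. If $\Sigma$ is not compact, the projection of $J(\operatorname{supp}P)\cap(I\times\Sigma)$ to $\Sigma$ is still compact. Enclose it in the interior of a compact domain with smooth boundary and double that domain. Extend the coefficients of $K$, leaving them unchanged near $I$ times the projection.

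For $f$ supported in $\operatorname{supp}P$, finite propagation speed and uniqueness show that $Ef$ is unchanged near $\operatorname{supp}P$. So the family $f_s$ constructed on the double also solves the original equation. ∎

### Essential self-adjointness

Suppose that a $C^1$ curve $v_s\in\mathfrak d$ solves $\dot v_s=Lv_s$. Since $q$ is symmetric, (2) gives
$$\Big|\frac d{ds}\|v_s\|^2\Big|\le2\|b\|\,\|v_s\|^2.\tag{5}$$
Solutions are therefore unique. For $v\in\mathfrak d$, Lemma 1 with $u=u_v$ provides the global solution $v_s=v-\kappa f_s$.

By (5), the maps $v\mapsto v_s$ extend to a strongly continuous group of bounded real-linear operators on $\mathfrak h$. The subspace $\mathfrak d$ is dense, invariant and contained in the domain of the generator. It is therefore a core [EN, II.1.7], and the generator is $\overline L$.

Since $b$ is bounded, $i\overline q=\overline L+ib$ also generates a group. So $iq\pm\lambda$ has dense range for large real $\lambda$, and $q$ is essentially self-adjoint on $\mathfrak d$.

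We pass to Fock space by the Carleman–Berezin argument; compare [BD, Theorem 3.13]. The operator $d\Gamma(q)$ is essentially self-adjoint on each $n$-particle part of $\mathcal D$. Suppose that $Q(P)^*\Psi=\pm i\Psi$, and put $B=\frac12a^*(b)$. Testing against $\mathcal D$ shows that each component $\Psi_n$ lies in the domain of $d\Gamma(\overline q)$, and that
$$d\Gamma(\overline q)\Psi_n+B\Psi_{n-2}+B^*\Psi_{n+2}=\pm i\Psi_n .$$
With $j_n=\operatorname{Im}\langle B\Psi_n,\Psi_{n+2}\rangle$, this gives $\pm\|\Psi_n\|^2=j_n-j_{n-2}$. Hence
$$\sum_{k\le n}\|\Psi_k\|^2\le|j_n|+|j_{n-1}|.$$
On the other hand, $|j_n|\le\|b\|(n+2)\|\Psi_n\|\|\Psi_{n+2}\|$, so $\sum_n|j_n|/(n+2)<\infty$. The right side of the last display therefore tends to zero along a subsequence, and $\Psi=0$.

### Localization and covariance

Fix an open $O\supset\operatorname{supp}P$. The kernel of $P$ is a limit of real symmetric finite sums
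$$p_n=\sum_j\lambda_{nj}\,f_{nj}\otimes f_{nj}$$
supported in a fixed compact subset of $O\times O$. The limit is taken in Hörmander's topology for the conormal bundle of the diagonal. To obtain these sums, apply [Hö, Theorem 8.2.3], take real symmetric parts, and approximate the resulting smooth kernels by finite sums.

Then $(\kappa\otimes\kappa)(p_n)\to b$, and $p_nu\to Pu$ in $C_c^\infty$ for every smooth $u$. So, in every quasifree Hadamard representation,
$$Q_n=\tfrac12\sum_j\lambda_{nj}\varphi(f_{nj})^2-\tfrac12\omega(p_n)\longrightarrow Q(P)\quad\text{on }\mathcal D .$$

Each $Q_n$ has a bounded one-particle part, so it is essentially self-adjoint on $\mathcal D$ by the argument above. Trotter's formula expresses $e^{itQ_n}$ as a strong limit of products of functions of the $\varphi(f_{nj})$. Convergence on a common core gives $e^{itQ_n}\to e^{itQ(P)}$ strongly [RS, VIII.21 and VIII.25]. Hence $e^{itQ(P)}\in\mathfrak M(O)$, which proves part 1.

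A normal isomorphism preserves these bounded strong limits. For $\iota$ as in §2, it follows that
$$\iota(e^{itQ(P)})=\exp it\Big(Q'(\psi_*P)+\tfrac12\operatorname{Tr}\big(P(\psi^*\omega'-\omega)\big)\Big).$$
By (3), the additional constant is exactly the change in $\tau$. Thus
$$\iota(e^{itT(h)})=e^{itT'(\psi_*h)}.\tag{6}$$

### The counterexample

In the massless vacuum, $\mathfrak h=L^2(\mathbb R^3)$. With $r=|k|$,
$$v^\sharp(t,x)=(2\pi)^{-3/2}\int e^{-irt+ikx}\,\frac{v(k)}{\sqrt{2r}}\,dk .$$
For $u=v^\sharp$ and $u'=v'^\sharp$, we have $\langle v',v\rangle=i\int(\bar u'\partial_tu-u\,\partial_t\bar u')\,dx$ at each time.

The real third-order operator
$$\mathcal B=\partial_t(t\partial_t+x\cdot\nabla+1)\partial_t$$
preserves solutions. It acts on $v$ as the formally skew operator $\hat{\mathcal B}=r(r\partial_r+\frac32)r$.

Choose real $\eta\in C_c^\infty(-1,1)$ with integral one, and real $\chi\in C_c^\infty(\mathbb R^3)$ equal to one on $|x|\le2$. Define $P\in\mathcal P$ by
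$$(Pu,u')=\frac12\int\eta(t)\chi(x)\big[u'\partial_t\mathcal Bu-(\partial_tu')\mathcal Bu+(u\leftrightarrow u')\big]\,dt\,dx .$$
Its order is at most four. Let $P_\infty$ be the operator obtained by replacing $\chi$ by $1$.

Take $v=r^{-5/2}\vartheta(r)\in\mathfrak h$, where $\vartheta$ is real and smooth, vanishes near $0$, and equals one for large $r$. Then
$$\hat{\mathcal B}v=r^{1/2}\vartheta'\in\mathfrak h,\qquad \langle v,\hat{\mathcal B}v\rangle=4\pi\int_0^\infty\vartheta\vartheta'\,dr=2\pi .$$

Put $u=v^\sharp$. Every $v'\in\mathfrak d$ decreases rapidly, and $v$ vanishes near $0$. So Plancherel's theorem and integration by parts give
$$(P_\infty\overline{v'^\sharp},u)=-i\langle v',\hat{\mathcal B}v\rangle .$$

By nonstationary phase, $u$ is smooth and rapidly decreasing with all derivatives on $\{|t|\le1,\ |x|\ge2\}$. Hence $f=(P_\infty-P)u$ is a Schwartz density, and $\kappa f$ is defined. The number $\langle v,\kappa f\rangle=((P_\infty-P)u,\bar u)$ is real, by symmetry of $P_\infty-P$.

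It follows that $v\in\operatorname{dom}q^*$, with
$$q^*v=-i\hat{\mathcal B}v-\kappa f,\qquad \operatorname{Im}\langle v,q^*v\rangle=-2\pi .$$
By (1), the one-particle vector $v$ lies in $\operatorname{dom}Q(P)^*$, and $Q(P)^*v=q^*v+\frac12a^*(b)v$. The last term is a three-particle vector, so $\langle v,Q(P)^*v\rangle$ is not real. Hence $Q(P)$ is not essentially self-adjoint. By part 1, the order of $P$ is exactly four. ∎

## 4. Dependence on the metric

From now on $d=4$. If $C\supset\operatorname{supp}(g-\mathring g)$ is compact, then $J_g^\pm(C)=J^\pm(C)$. The resolvent identities
$$A_g=A-AD_gA_g=A-A_gD_gA$$
hold, as do their transposes for $R$. They imply
$$(1-D_gA_g)^{-1}=1+D_gA,\qquad (1-R_gD_g)E(1-D_gA_g)=E_g .$$

So $\kappa_g$ is a one-particle structure for $K_g$ with range $\mathfrak d$, and it agrees with $\kappa$ outside $J^+(C)$. The same identities give $(\kappa_g)_{g'}=\kappa_{g'}$. The real solution associated with $v$ is $u_v^g=(1-R_gD_g)u_v$.

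The metrics of a smooth family have a common Cauchy temporal function, locally in the parameter. By energy estimates, their Green operators depend smoothly on the parameter. Writing $P=\partial K_g$, we have
$$\partial A_g=-A_gPA_g,\qquad \partial\kappa_g=-\kappa_gPA_g,\qquad \partial\omega_g=-R_gP\omega_g-\omega_gPA_g.\tag{7}$$

**Lemma 2.** *Let $(g_s,V_s)$ be a smooth finite-dimensional family of compactly supported perturbations of the metric and the potential.*

1. *Each $\kappa_s$ is Hadamard. If $P_s\in\mathcal P$ is a smooth family with fixed order and support, then $b_s=(\kappa_s\otimes\kappa_s)(P_s)$ is smooth in $\mathfrak h\otimes\mathfrak h$.*
2. *For each $n$, the kernel $w_s=\omega_s-H_s$ is jointly $C^n$ in $(s,x,y)$ near the diagonal, provided the truncation order of $H$ is large enough.*

*Proof.* Call a locally bounded family of distributions *uniformly regular* at $(s_0,x,\zeta)$ if its localized Fourier transform decreases rapidly in a cone around $\zeta$, uniformly for $s$ near $s_0$.

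The microlocal elliptic and propagation estimates for $K_{s_0}$ hold with uniform constants for nearby $K_s$; see [Va, §2.7] for this stability. They extend to Hilbert-valued distributions by summing over an orthonormal basis. So uniform regularity obeys the usual elliptic and propagation theorems.

Differentiating $K_s\kappa_s=0$ expresses $K_s\partial_s^\alpha\kappa_s$ through differential operators applied to lower $s$-derivatives of $\kappa_s$. Outside $J^+(C)$ we have $\kappa_s=\kappa$, and every null geodesic leaves $J^+(C)$ towards the past. By induction on $|\alpha|$, each $\partial_s^\alpha\kappa_s$ is uniformly regular outside $\mathcal N_{g_s}$.

In local coordinates, $b_s$ is a finite sum of integrals of
$$\widehat{\chi\kappa_s}(\zeta)\otimes\widehat{\chi\kappa_s}(\zeta')\;\hat p_s(-\zeta-\zeta')$$
against polynomials, where $p_s$ is a test function. Outside a small cone around $\zeta'=-\zeta$, the last factor decreases rapidly. Inside that cone, one of the first two factors does. The same holds after differentiation in $s$. This proves part 1.

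It also follows that all $s$-derivatives of $\omega_s(x,y)=\langle\kappa_s(x),\kappa_s(y)\rangle$ are uniformly regular outside
$$\Gamma=\big((-\mathcal N_{g_s}\cup0)\times(\mathcal N_{g_s}\cup0)\big)\setminus0 .$$
The same is true of $H_s$. Up to smooth factors, its terms are pullbacks of the flat distributions $1/\sigma_+$ and $\log\sigma_+$ under the submersion that sends $(s,x,y)$ to the $g_s$-normal coordinates of $y$ at $x$. By the pullback theorem, every covector in their joint wavefront set has its spacetime part in $\Gamma$, and that part is nonzero.

Next, $2\operatorname{Im}w_s$ is $E_s$ minus its truncated Hadamard expansion. This remainder is obtained by applying $A_s$ and $R_s$ to the errors of the truncated advanced and retarded expansions. The joint regularity of those errors tends to infinity with the truncation order. By energy estimates, so does the joint regularity of $\operatorname{Im}w_s$.

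Finally, $w_s=\bar w_s+2i\operatorname{Im}w_s$, and the $s$-derivatives of $\bar w_s$ are uniformly regular outside $-\Gamma$. Since $\Gamma\cap-\Gamma=\emptyset$, a high enough truncation gives any prescribed finite order of Fourier decay, in all directions, for any prescribed finite number of $s$-derivatives. This proves part 2. ∎

### The one-particle scattering map

For $v\in\mathfrak d$ define
$$\Theta_gv=v-\kappa_g(D_gu_v).\tag{8}$$
The resolvent identities show that $\Theta_g$ is a real-linear bijection of $\mathfrak d$, with inverse $v\mapsto v+\kappa(D_gu_v^g)$.

If $f$ is real and supported outside $J^-(\operatorname{supp}(g-\mathring g))$, then $D_gEf=D_gAf$, and so $\Theta_g\kappa f=\kappa_gf$. Thus $\Theta_g$ induces $\beta_g$.

We also have
$$u^g_{\Theta_gv}=u_v^g-E_gD_gu_v=(1-A_gD_g)u_v .$$
Differentiating (8) along a path by means of (7) therefore gives
$$\partial_s\Theta_sv=-\kappa_s\big(P_s(1-A_sD_s)u_v\big)=L_s\Theta_sv.\tag{9}$$
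Here $P_s=\partial_sK_{g_s}$, and $L_s=iq_s-ib_s$ is the operator (2) formed with $\kappa_s$ and $P_s$.

The form $2\operatorname{Im}\langle L_sv,v'\rangle=-(P_su_v^{g_s},u_{v'}^{g_s})$ is symmetric. So along paths from $\mathring g$ the map $\Theta_s$ is symplectic. By (5), $\Theta_s$ and $\Theta_s^{-1}$ extend to locally uniformly bounded, strongly continuous families on $\mathfrak h$. The same holds for the real adjoint $\Theta_s^T=-i\Theta_s^{-1}i$.

For $G_s=\Theta_s^T\Theta_s$, equation (9) gives
$$\partial_sG_s=-2\Theta_s^T\,ib_s\,\Theta_s.\tag{10}$$
The right side is continuous in Hilbert–Schmidt norm by Lemma 2. Hence **$G_s-1$ is $C^1$ in Hilbert–Schmidt norm**. The same argument applies to families with several parameters.

## 5. Flatness

By (3), $\tau$ is a one-form on $\mathcal G$, evaluated at $g$ in the state $\omega_g$. By Lemma 2 it is smooth on smooth families. Write $b_h=(\kappa_g\otimes\kappa_g)(P_h)$.

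**Proposition 3.** *The two-form $F(h,k)=d\tau(h,k)+\operatorname{Im}\langle b_h,b_k\rangle$ vanishes.*

This is the integrability condition of perturbative agreement, and the idea of deriving it from conservation is due to Hollands and Wald [HW]; see also [Z, SZ]. We give a direct proof for the prescription (3).

*Proof.* We drop the subscript $g$ and put $w=\omega-H$. Second variations of $K$ are symmetric, so
$$F(h,k)=\tfrac12\operatorname{Tr}(P_k\,\delta_hw-P_h\,\delta_kw)+\operatorname{Im}\langle b_h,b_k\rangle+F_C(h,k),\tag{11}$$
where $F_C$ is a local bidifferential expression coming from $C^{ab}$.

The linear map $h\mapsto\delta_hw$ is continuous into distributions near the diagonal and takes values in $C^2$. By the closed graph theorem it is continuous into $C^2$. So $F$ is a bidistribution. In Steps 1 and 2, $m^2$ may be any smooth function.

**Step 1: $F$ is independent of the state.** Add a smooth real symmetric bisolution $w_0$ to $\omega$. By (7) and $R^T=A$, the first term of (11) changes by
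$$-\operatorname{Tr}(P_kRP_hw_0)+\operatorname{Tr}(P_hRP_kw_0)=-\operatorname{Tr}(P_hEP_kw_0).$$
For the second term we use $\operatorname{Im}\omega=E/2$ and
$$\langle b_h,b_k\rangle=\int P_h(x,x')P_k(y,y')\,\omega(x,y)\,\omega(x',y').$$
Its imaginary part changes by $+\operatorname{Tr}(P_hEP_kw_0)$. The two changes cancel.

**Step 2: $F$ is local.** Suppose that $\operatorname{supp}k\cap J^-(\operatorname{supp}h)=\emptyset$. Then $F_C(h,k)=0$, and the variations of $H$ do not contribute to (11). By (7), $\delta_k\omega$ vanishes near $\operatorname{supp}h\times\operatorname{supp}h$.

Near $\operatorname{supp}k\times\operatorname{supp}k$, the support properties of $R$ and $A$ and the identity $E=-i(\omega-\omega^T)$ give
$$\delta_h\omega=EP_h\omega-\omega P_hE=i(\omega^TP_h\omega-\omega P_h\omega^T)=-2\operatorname{Im}\langle b_h,\kappa\otimes\kappa\rangle .$$
Pairing with $\frac12P_k$ yields $-\operatorname{Im}\langle b_h,b_k\rangle$. So $F(h,k)=0$.

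Any two distinct points have neighbourhoods that satisfy the support condition in one of the two orders. Hence $F$ is supported on the diagonal. Locally it has the form
$$F(h,k)=\sum_{|\alpha|\le n}(c_\alpha,\partial^\alpha h\otimes k)$$
with distributional coefficients $c_\alpha$ [Hö, Theorem 2.3.5].

Expression (11) is unchanged when the spacetime and the state are restricted to a causally convex open set containing the supports. Together with Step 1, this shows that $F$ near a point depends only on $(g,m^2)$ near that point, and does so covariantly.

**Step 3: gauge invariance for constant $m^2$.** Let $\psi_r$ be the flow of a compactly supported vector field $X$, and consider the family $\psi_r^*(g+sh)$. By (4), $\tau(\partial_r)=0$ and $b_{\mathcal L_Xg}=0$.

The map $\psi_r$ is the identity in the past, so it pulls back $\omega_{g+sh}$ to $\omega_{\psi_r^*(g+sh)}$. Hence $\tau(\partial_s)$ is independent of $r$. It follows that
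$$F(\mathcal L_Xg,h)=0.\tag{12}$$

**Step 4: $F=0$ for flat metrics with $m=0$, for every $\ell$.** By Step 2 it suffices to treat Minkowski space. There $F$ has constant coefficients, and its full symbol $c(\zeta)(h,k)$ is a Lorentz-invariant polynomial. The complexified connected Lorentz group contains $-1$, so $c$ is even in $\zeta$. Antisymmetry of $F$ then makes $c(\zeta)$ an antisymmetric bilinear form.

For timelike $\zeta$, equation (12) shows that $c(\zeta)$ descends to an $SO(3)$-invariant bilinear form on $\operatorname{Sym}^2(\zeta^\perp)$. This representation is the sum of spin $0$ and spin $2$, so every invariant bilinear form on it is symmetric. Thus $c(\zeta)=0$ for timelike $\zeta$, and hence for all $\zeta$.

**Step 5: $F$ has order at most two.** Formula (11) is invariant under the rescaling
$$(g,h,k,m^2,\ell,\omega)\mapsto(\lambda^{-2}g,\ \lambda^{-2}h,\ \lambda^{-2}k,\ \lambda^2m^2,\ \ell/\lambda,\ \lambda^2\omega).$$
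Work in coordinates near a point $x_0$. For $h,k$ supported in the unit ball, put $h^{x,\lambda}=h((\cdot-x)/\lambda)$, and define $k^{x,\lambda}$ likewise. Scaling and covariance give
$$F^\ell_{g,m^2}(h^{x,\lambda},k^{x,\lambda})=F^{\ell/\lambda}_{g(x+\lambda\,\cdot),\,\lambda^2m^2}(h,k).\tag{13}$$

Let $\hat g_{x,\lambda}$ be the pullback of the constant metric $g(x)$ under the map
$$y^a\mapsto y^a+\tfrac\lambda2\Gamma^a_{bc}(x)y^by^c .$$
This metric is flat, and $g(x+\lambda y)=\hat g_{x,\lambda}(y)+\lambda^2e_{x,\lambda}(y)$ with $e$ jointly smooth.

Consider the metrics $\hat g_{x,\lambda}+\mu e_{x,\lambda}$ with mass squared $\mu m^2$. Cut them off, outside a larger ball, to the metric $g(x_0)$ and mass zero. For $(x,\lambda,\mu)$ near $(x_0,0,0)$, they form a smooth family of small compactly supported perturbations of Minkowski space.

By Lemma 2, $F(h,k)$ is smooth in $(x,\lambda,\mu)$. It is affine in $\log\ell$, and by Step 4 it vanishes at $\mu=0$ for every $\ell$. Setting $\mu=\lambda^2$, we find that (13) is $O(\lambda^2|\log\lambda|)$, uniformly for $x$ near $x_0$.

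On the other hand, as distributions in $x$,
$$\lambda^{n-4}F(h^{x,\lambda},k^{x,\lambda})\longrightarrow\sum_{|\alpha|=n}c_\alpha\int\partial^\alpha h\otimes k\qquad(\lambda\to0).$$
For $n\ge3$ the limit must be zero. Since $h$ and $k$ are arbitrary, the top coefficients vanish. By descent we may take $n\le2$.

**Step 6: the remaining orders.** Let $c(\zeta)$ now be the principal symbol of order $n$. The following linear algebra applies to its distributional coefficients after smearing. By (12), $c(\zeta)$ annihilates every tensor $\zeta_{(a}X_{b)}$, in either argument.

Suppose that $n=2$, and write $c(\zeta)(h,k)=c^{ab,cd,ef}h_{ab}k_{cd}\zeta_e\zeta_f$. Antisymmetry of $F$ makes this tensor antisymmetric under exchange of the first two pairs.

We use an identity familiar from Lovelock's theorem [Lo]. Let $t^{ab,ef}$ be symmetric in each pair and satisfy
$$t^{ab,ef}+t^{ae,bf}+t^{af,be}=0 .$$
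Add this relation to the one with $b$ in the distinguished position, and subtract those with $e$ and with $f$ in that position. The result is $t^{ab,ef}=t^{ef,ab}$.

So $c$ is symmetric under exchange of the first and third pairs, and under exchange of the second and third. It is then symmetric under exchange of the first two pairs, and hence zero.

For $n=1$, suppress the indices of $k$. The coefficient $t^{ab,e}$ is symmetric in $a,b$ and antisymmetric in $b,e$, so it vanishes. For $n=0$, the coefficient annihilates all tensors $\zeta_{(a}X_{b)}$, and these span the symmetric tensors. Thus $F=0$. ∎

## 6. Proof of Theorem B

We use two standard facts about Fock space.

**Shale's theorem** ([Sh]; [DG, Ch. 11]). Let $\Theta$ be bounded, invertible and symplectic, and suppose that $G=\Theta^T\Theta$ differs from $1$ by a Hilbert–Schmidt operator. Then there is a unique unitary $S^0$ with
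$$S^{0*}W(v)S^0=W(\Theta v)\quad(v\in\mathfrak h),\qquad \langle\Omega,S^0\Omega\rangle>0 .$$
The operator $Z=(G-1)(G+1)^{-1}$ is antilinear, symmetric and Hilbert–Schmidt, with operator norm less than one, and
$$S^0\Omega=\det(1-Z^2)^{1/4}\exp\big(\tfrac12a^*(Z)\big)\Omega.\tag{14}$$
This vector depends smoothly on $Z$, in the graph norm of every power of the number operator. Indeed, the exponential is a locally bounded holomorphic function of $Z$, and replacing $Z$ by $(1+\varepsilon)Z$ gives exponential decay in the particle number.

**Araki's duality** [A]. For closed real subspaces of $\mathfrak h$, write $\mathfrak M(\mathsf H)=W(\mathsf H)''$, and let $\mathsf H'$ be the symplectic complement. Then
$$\mathfrak M(\mathsf H)'=\mathfrak M(\mathsf H'),\qquad \mathfrak M(\mathsf H_1)\cap\mathfrak M(\mathsf H_2)=\mathfrak M(\mathsf H_1\cap\mathsf H_2).$$

### Construction and property (b)

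Along a smooth path, let $S_s^0$ be Shale's implementer of $\Theta_s$. Let $Q_s$ be the Wick square of $P_s$ formed with $\kappa_s$. By (10) and (14), $\Psi_s=S_s^0\Omega$ is $C^1$ in all the graph norms just mentioned.

Fix $s$, and let $U_r$ be Shale's implementer of $\Theta_r\Theta_s^{-1}$. By (10), its parameter $Z$ vanishes at $r=s$ and has derivative $-ib_s$ there. Hence
$$\partial_rU_r\Omega|_{r=s}=-\tfrac i2a^*(b_s)\Omega=-iQ_s\Omega .$$

Since $W(\mathfrak h)$ is irreducible, $S_r^0=z_rS_s^0U_r$ for a phase $z_r$. This phase equals $\langle\Psi_s,\Psi_r\rangle/\langle\Omega,U_r\Omega\rangle$, so it is differentiable. Therefore
$$\partial_s\Psi_s=-iS_s^0(Q_s+\alpha_s)\Omega,\tag{15}$$
where $\alpha=i\langle\Psi,d\Psi\rangle$ is a real continuous one-form.

Now let $X=W(v_0)\Phi(v_1)\cdots\Phi(v_n)$ with $v_j\in\mathfrak d$. Then
$$S_s^0X\Omega=W(\Theta_s^{-1}v_0)\,\Phi(\Theta_s^{-1}v_1)\cdots\Phi(\Theta_s^{-1}v_n)\Psi_s .$$
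This is $C^1$ by the number estimates. By (9), $\partial_s\Theta_s^{-1}v=-\Theta_s^{-1}L_sv$. So, by (2), differentiating the arguments contributes $-iS_s^0[Q_s,X]\Omega$. For the Weyl factor, (2) is applied term by term to the exponential series. Adding the contribution of (15) gives
$$\partial_sS_s^0=-iS_s^0(Q_s+\alpha_s)\quad\text{on }\mathcal V .$$

Define
$$S(g)=\exp\Big(-i\int(\tau-\alpha)\Big)\,S_g^0,\tag{16}$$
where the integral runs along the path from $\mathring g$ to $g$. Since $Q_s+\tau(\dot g_s)=\frac12T_{g_s}(\dot g_s)$, property (b) holds.

On a smooth two-parameter family, $\Psi$ is $C^1$. Stokes' formula holds for $C^1$ maps by smooth approximation. With (15) it gives
$$\oint\alpha=-2\iint\operatorname{Im}\langle\partial_1\Psi,\partial_2\Psi\rangle=-\iint\operatorname{Im}\langle b_1,b_2\rangle .$$
Thus $\oint(\tau-\alpha)=\iint F=0$ by Proposition 3. So (16) depends only on the homotopy class of the path.

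### Property (a) and uniqueness

The unitary $S(g)$ implements $\Theta_g$, and hence $\beta_g$.

Let $O\supset\operatorname{supp}(g-\mathring g)$ be open. By (8) and continuity, $(\Theta_g-1)\mathfrak h\subset\mathsf H(O)$. For $v\in\mathsf H(O)'$ and any $v'\in\mathfrak h$,
$$\operatorname{Im}\langle\Theta_g^{-1}v-v,v'\rangle=\operatorname{Im}\langle v,(\Theta_g-1)v'\rangle=0 .$$
So $\Theta_gv=v$, and $S(g)$ commutes with $W(v)$. By duality, $S(g)\in\mathfrak M(O)$.

Next we show that each relatively compact $O$ lies in a relatively compact open $O_1$ with
$$\mathfrak M(O)\cap\mathfrak M(O_1)'=\mathbb C1.\tag{17}$$
Let $\chi(t)$ equal zero in the far past and one in the far future. Choose $O_1$ to contain $\overline O$ and the compact set $J(\overline O)\cap\operatorname{supp}d\chi$.

Suppose that $v\in\mathsf H(O_1)'$ and $v=\lim\kappa f_n$, with $f_n$ real and supported in $O$. Then $Ef_n\to u_v=0$ as distributions on $O_1$. The test densities $\tilde f_n=-[K,\chi]Ef_n$ therefore tend to zero as distributions, with supports in a fixed compact set. Also $\kappa\tilde f_n=\kappa f_n$, because $f_n-\tilde f_n=K(\chi Af_n+(1-\chi)Rf_n)$.

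For $v'\in\mathfrak d$ the function $v'^\sharp$ is smooth, so
$$\langle v',v\rangle=\lim_n(\tilde f_n,\overline{v'^\sharp})=0 .$$
Hence $v=0$, and Araki's relations give (17).

By (17), two families satisfying (a) differ by scalar phases. Property (b), applied to $\Omega$, makes these phases constant along paths. This proves uniqueness.

### Properties (c), (d) and (e)

For a path $g_r$, put $U_r=S(g_0)^*S(g_r)$. We claim that $U_r$ is determined by the operators $T_{g_r}(\dot g_r)$ on $\mathcal D$.

These operators determine $L_r$ through (2). They therefore determine $\Theta_r\Theta_0^{-1}$, by (9) and the uniqueness estimate (5). By irreducibility of $W(\mathfrak h)$, this fixes $U_r$ up to a phase. The equation $\partial_rU_r\Omega=-\frac i2U_rT_{g_r}(\dot g_r)\Omega$ and the condition $U_0=1$ fix that phase.

Property (c) follows from the claim, because $(\kappa_g)_{g'}=\kappa_{g'}$. Property (e) follows because the stress tensor vanishes along $\psi_r^*g$, by (4).

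For (d), enlarge $C_-$ to a compact neighbourhood whose $g$-past still misses $C_+$. This past is the same for $g$ and for $g+k_r$. So for $f$ supported in that neighbourhood,
$$A_{g+h_1+k_r}f=A_{g+k_r}f,\qquad \kappa_{g+h_1+k_r}f=\kappa_{g+k_r}f .$$
The two metrics also agree there. Hence $T_{g+h_1+k_r}(\dot k_r)=T_{g+k_r}(\dot k_r)$. The claim now gives
$$S(g+h_1)^*S(g+h_1+k_1)=S(g)^*S(g+k_1),$$
which is (d).

### Property (f)

The statement about $T$ is (6). For the statement about $S$, choose a relatively compact open $O$ containing the supports of the perturbations along a path $g_s$ from $\mathring g$. Choose $O_1$ as in (17), and take $\iota$ on $\mathfrak M(O_1)$. Put $S_s=S(g_s)$ and $S'_s=S'(\psi_*g_s)$.

For real $f$ supported in $O_1$,
$$\Theta_s\kappa f=\kappa\big(f-(1-D_sA_s)D_sEf\big).$$
The argument on the right is again supported in $O_1$. Green operators restrict to causally convex subregions, so this formula commutes with $\psi_*$.

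Thus $S_s$ and $\iota^{-1}(S'_s)$ both lie in $\mathfrak M(O)$ and implement the same automorphism of $\mathfrak M(O_1)$. By (17),
$$\iota(S_s)=e^{i\theta(s)}S'_s$$
for a continuous real function $\theta$ with $\theta(0)=0$.

Fix $s$. By Theorem A, $\mathcal D$ is a core for the self-adjoint operator $T_s=T_{g_s}(\dot g_s)$. So property (b) and Chernoff's product formula [EN, III.5.2] give
$$(S_s^*S_{s+t/n})^n\longrightarrow e^{-itT_s/2}$$
strongly, uniformly for $t\in[0,1]$. The same holds on $M'$.

For $f$ supported in $O$, the map $\iota$ sends $W(\kappa_sf)$ to $W(\kappa'_s\psi_*f)$. So (6) applies on $(M,g_s)$ and identifies the two limits. Consequently
$$\exp\big(in[\theta(s+t/n)-\theta(s)]\big)\longrightarrow1$$
uniformly for $t\in[0,1]$.

The exponent is continuous in $t$ and vanishes at $t=0$, so it tends to zero uniformly. Every small $\delta>0$ equals $t/n$ for some $n$ and some $t\in[\frac12,1]$. Hence the right derivative of $\theta$ at $s$ is zero. A continuous function with zero right derivative everywhere is constant, so $\theta=0$. This completes the proof of Theorem B. ∎

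The idea of fixing a scattering phase by parallel transport appears in [LM] and [SZ].
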